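\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}{Fact}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{problem}{Problem}
\newenvironment{reminder}[1]{\medskip\noindent{\bf Reminder of #1.} \em}{\smallskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cell}{\operatorname{cell}}

\title{Online Matrix-Vector Multiplication with Almost No Warm-Up}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Online Matrix-Vector Multiplication (OMV), an $n\times n$ matrix must be multiplied by $q$ vectors that arrive one at a time. Larsen and Williams [SODA'17] solve the Boolean problem in $n^2/2^{\Omega(\sqrt{\log n})}$ amortized time per vector, after a warm-up of $2^{\omega(\sqrt{\log n})}$ vectors. For $q$ vectors, their analysis gives a total time no better than $n^2\sqrt q$.

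We show that the warm-up can be almost entirely removed, and for a much larger saving. For every $\eps>0$ there is a $c>0$ such that any $q\le n^{c/(\log\log n)^5}$ online products over $\F_2$ can be computed deterministically in $O(n^2q^{\eps})$ \emph{total} time, preprocessing included. Over the Boolean semiring the bound is $O(n^2(q\log n)^\eps)$, with a randomized algorithm. Thus the optimal exponent of $q$ is zero, up to $q=2^{(\log n)^{1-o(1)}}$. In particular, $n$ vectors take $n^3/2^{(\log n)^{1-o(1)}}$ time. The algorithm repeatedly turns linear forms in $D$ variables into bilinear forms in about $\sqrt D$ variables, at almost no cost in storage.

We also show that the first $2^{\Omega(\sqrt{\log n})}$ Boolean products take $n^2(\log n)^{O(1)}$ time in total, which is optimal up to logarithmic factors. Our results do not refute the OMV conjecture.
\end{abstract}

\section{Introduction}

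We study the following problem, both over the Boolean semiring and over the field $\F_2$.

\begin{problem}[OMV with $q$ queries]
A matrix $M\in\{0,1\}^{n\times n}$ is given, and vectors $v_1,\dots,v_q\in\{0,1\}^n$ are revealed in turn. The product $Mv_i$ must be reported before $v_{i+1}$ is revealed. The cost is the total running time, including all time spent on preprocessing $M$.
\end{problem}

If the vectors are known in advance, rectangular matrix multiplication~\cite{Cop82} handles $n^{0.1}$ of them in $n^{2+o(1)}$ time, nearly the price of one. Far less is known online. For $q=n$, the OMV conjecture of Henzinger, Krinninger, Nanongkai and Saranurak~\cite{HKNS15} asserts that the Boolean problem has no $O(n^{3-\eps})$ time algorithm for any $\eps>0$. It underlies many conditional lower bounds for dynamic problems.

Williams~\cite{Wil07} saved a factor of $\log^2 n$ per query over any fixed finite semiring, after $n^{2+\eps}$ preprocessing. Larsen and Williams~\cite{LW17} saved a factor of $2^{\Omega(\sqrt{\log n})}$ over the Boolean semiring, amortized over $2^{\omega(\sqrt{\log n})}$ queries. To our knowledge these are the best published savings over $\F_2$ and over the Boolean semiring, respectively. In the cell probe model, Chakraborty, Kamma and Larsen~\cite{CKL18} answer Boolean queries with $\tilde O(n^{3/2})$ probes. Recently Alman and Vassilevska Williams~\cite{AVW26} refuted several \emph{hinted} variants of the conjecture, in which part of a query is announced early.

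An OMV algorithm can be judged by the saving it eventually reaches, and by what it must invest to get there. The second measure decides the cost of short query sequences. The algorithm of~\cite{LW17} invests $n^2Z$ time to save a factor of at most $Z$ per query, so its bound for $q$ queries is at least $n^2\sqrt q$. Even a data structure with $n^{2-\delta}$ query time would not settle this question by itself. If it needs $n^{2+a}$ preprocessing with $a>0$, then applying it to square blocks of the best size gives $n^2q^{a/(a+\delta)}$, still a fixed power of $q$. How many online products can be had for roughly the price of one?

\subsection{Our Results}

\paragraph{Many products for nearly the price of one.} We show that the power of $q$ can be made arbitrarily small, for $q$ as large as $2^{(\log n)^{1-o(1)}}$.\footnote{We work on a word RAM with $O(\log n)$-bit words. Logarithms are binary, $\tilde O$ hides factors polylogarithmic in $n$, and ``whp'' means with probability $1-n^{-C}$ for any desired constant $C$. Implicit constants may depend on $\eps$.}

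\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $c>0$ such that the following holds with $\gamma=c/(\log\log n)^5$. For every $q$, not necessarily known in advance, OMV with $q$ queries over $\F_2$ can be solved deterministically in total time
\[O\big(n^2q^{\eps}+q\,n^{2-\gamma}\big).\]
Over the Boolean semiring it can be solved in total time $O\big(n^2(q\log n)^{\eps}+q\,n^{2-\gamma}\big)$, by a randomized algorithm whose answer to each query is correct whp.
\end{theorem}

This improves the main theorem of~\cite{LW17} in both measures. The amortized time is about $n^2/q^{1-\eps}$ from the start, and it keeps falling until the saving reaches $2^{\Omega(\log n/(\log\log n)^5)}$. For $q\le n^\gamma$ no smaller exponent of $q$ can be hoped for, as the matrix has to be read. We stress that $\gamma$ tends to zero, so the theorem falls short of refuting the OMV conjecture.

Theorem~\ref{thm:main} comes from a static data structure with worst-case query time.

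\begin{theorem}\label{thm:ds}
For every $\eps>0$ there is a $c>0$ such that, for every $2\le S\le n^{c/(\log\log n)^5}$, a matrix $M\in\F_2^{n\times n}$ can be preprocessed deterministically in $O(n^2S^\eps)$ time and space, after which any product $Mv$ is computed in $O(n^2/S)$ worst-case time.
\end{theorem}

\paragraph{Polylogarithmic overhead.} For savings of the size obtained in~\cite{LW17}, the factor $q^\eps$ can be removed from the Boolean bound. This needs only a refinement of the method of Larsen and Williams.

\begin{theorem}\label{thm:polylog}
There is a $c>0$ such that Boolean OMV with $q\le 2^{c\sqrt{\log n}}$ queries can be solved whp in $\tilde O(n^2)$ total time.
\end{theorem}

\subsection{Intuition}

We outline the proof of Theorem~\ref{thm:ds}. Cut $M$ into tall blocks. For each block we store a table of parities of its entries. The table is barely larger than the block, and every product can be recovered from a small fraction of it. There are three steps.

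\begin{enumerate}
\item \emph{Blocks of constant size.} The Four Russians method saves a factor $b$ by enlarging the table by a factor $2^b/b$, which is far too much for us. Instead we save a factor exponential in $h$ while enlarging the table by a factor $O(h)$.

\item \emph{From linear to bilinear.} For a block with $D$ columns, each row hashes the query into $H\approx\sqrt D$ buckets. Computing with the bucket sums gives each column its correct contribution, plus an error that lies in a subspace of relative dimension about $1/H$. These $D$ subspaces together are too large. So we use three hashes and the identity
\[(v+e_1)(v+e_2)+(v+e_1)(v+e_3)+(v+e_2)(v+e_3)=v+e_1e_2+e_1e_3+e_2e_3\]
over $\F_2$. Only products of two errors survive, and they have relative dimension about $1/H^2$. The errors of all columns now fit into half of the space, and interpolation removes them.

\item \emph{Recursion.} What remains is to evaluate bilinear forms on pairs of vectors of length $H$. A table for $H$ columns can be applied to both arguments, which squares its saving.
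\end{enumerate}

Step~1 rests on a known idea from private information retrieval. A low-degree polynomial in $y+y'$ splits into a part of half the degree in $y$ and a part of half the degree in $y'$~\cite{BGKL03,BIM04}; see also~\cite{CLP17,DE19}. Henzinger and Ragavan~\cite{HR26} obtain the two parts by reading two Hamming balls of one truth table, and we use this as they do. Step~2 uses Nisan--Wigderson designs~\cite{NW94} and covering codes.

\section{Online Multiplication with Almost No Warm-Up}

We first prove:

\begin{reminder}{Theorem~\ref{thm:ds}}
For every $\eps>0$ there is a $c>0$ such that, for every $2\le S\le n^{c/(\log\log n)^5}$, a matrix $M\in\F_2^{n\times n}$ can be preprocessed deterministically in $O(n^2S^\eps)$ time and space, after which any product $Mv$ is computed in $O(n^2/S)$ worst-case time.
\end{reminder}

Vectors, matrices and polynomials are over $\F_2$. A \emph{circuit} consists of two-input XOR gates and may use the constant $0$. We identify points of $\{0,1\}^m$ with subsets of $[m]$, and functions on $\{0,1\}^m$ with multilinear polynomials. Write $x^A=\prod_{i\in A}x_i$. A polynomial is \emph{supported on} a family $\cF$ if it uses only monomials $x^A$ with $A\in\cF$. The following is standard.

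\begin{fact}\label{fact:mobius}
Let $\cF\subseteq\{0,1\}^m$ be closed under taking subsets, and let $z\in\{0,1\}^m$. For any values prescribed on $z+\cF$, exactly one polynomial supported on $\cF$ takes them, and $2m|\cF|$ gates compute its coefficients from the values. All $2^m$ values of any multilinear polynomial can be computed from its coefficients with $m2^m$ gates.
\end{fact}

\begin{proof}
The value of $\sum_A c_Ax^A$ at $B$ is $\sum_{A\subseteq B}c_A$. On arrays indexed by $\cF$, this map is the product of the $m$ involutions ``add entry $B\setminus\{i\}$ to entry $B$, for all $B\ni i$''. This proves the case $z=0$ and the last statement. The substitution $x_i\mapsto x_i+1$ adds $c_B$ to $c_{B\setminus\{i\}}$ for all $B\ni i$. It keeps the support inside $\cF$, and gives the general case.
\end{proof}

\begin{definition}
An \emph{$(N,D)$-scheme} with parameters $(s,t,\kappa)$, where $s\ge D$ and $t,\kappa\ge1$, consists of
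\begin{itemize}
\item an \emph{encoder}, a circuit with at most $\kappa sN$ gates that maps $M\in\F_2^{N\times D}$ to a table of $sN$ bits;
\item for each $v\in\F_2^D$, a list of $tN$ table positions and a \emph{decoder}, a circuit with at most $\kappa tN$ gates that maps the bits in these positions to $Mv$, for every $M$.
\end{itemize}
\end{definition}

Our goal is a scheme with $s$ close to $D$ and $t$ much smaller than $D$, with as few rows as possible.

\paragraph{Blocks of constant size.} The first scheme needs exponentially many rows, so we use it only for constant $h$.

\begin{lemma}\label{lem:base}
Let $h$ be a positive multiple of $4$, let $D=2^h$, and let $N=2^{hD}$. There is an $(N,D)$-scheme with $s=(h+3)2^h$, $t\le(h+3)2^{0.82h}$, and $\kappa$ depending only on $h$.
\end{lemma}

\begin{proof}
Let $g$ be a homogeneous multilinear polynomial of degree $d$ in $h$ variables. Expanding each monomial of $g(y+y')$, and separating the terms by their degree in $y'$, gives
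\begin{equation}\label{eq:split}
g(y+y')=\sum_{|A|\le d/2}(y')^A\,\partial_Ag(y)+\sum_{|A|<d/2}y^A\,\partial_Ag(y').
\end{equation}
Here $\partial_Ag(y)=\sum_{B\subseteq A}g(y+B)$ is the derivative in the variables of $A$. It is a sum of values of $g$ within Hamming distance $|A|$ of $y$.

Index the rows by $x=(x_1,\dots,x_D)\in(\F_2^h)^D$. A \emph{$j$-line} is a set of $2^h$ rows obtained by fixing every component except $x_j$. On a $j$-line, column $j$ of $M$ is a function $f$ of $x_j$. By Fact~\ref{fact:mobius}, there are unique polynomials $f^0,f^1$ of degree at most $h/2$ that agree with $f$ on the points of weight at most $h/2$ and at least $h/2$, respectively. For each $j$ and each $j$-line, store the truth tables of the $h+2$ homogeneous parts of $f^0$ and $f^1$. This takes $(h+2)ND$ bits.

Fix a row $x$, a column $j$ and any $y\in\F_2^h$. On the $j$-line through $x$, take $f^0$ if $x_j$ has weight at most $h/2$, and $f^1$ otherwise. Applying~\eqref{eq:split} with $y'=x_j+y$ to its homogeneous parts, and adding, gives
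\[M[x,j]=\phi_j(x,y)+\phi'_j(x,y).\]
The term $\phi_j(x,y)$ collects the first sums, and is a parity of bits stored for this line at points within distance $h/4$ of $y$. The term $\phi_j'(x,y)$ collects the second sums, and is such a parity at points within distance $h/4$ of $x_j+y$. We also store $T(x,y)=\sum_j\phi_j(x,y)$ for all $x$ and $y$. This takes $ND$ more bits, so $s=(h+3)D$.

Given $v$, put $y(x)=\sum_jv_jx_j$. Then
\[(Mv)[x]=T(x,y(x))+\sum_{j:\,v_j=0}\phi_j(x,y(x))+\sum_{j:\,v_j=1}\phi'_j(x,y(x)).\]
The point $a=\sum_{i\ne j}v_ix_i$ is constant along each $j$-line. If $v_j=0$ then $y(x)=a$, and if $v_j=1$ then $x_j+y(x)=a$. In either case all rows of the line need only the ball of radius $h/4$ around $a$, in each of the line's $h+2$ truth tables. This ball has at most $2^{0.82h}$ points, by the entropy bound. There are $D\cdot N/2^h=N$ lines, so we read at most $N+N(h+2)2^{0.82h}$ bits. All maps are linear in $M$, so they have circuits whose size depends only on $h$.
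\end{proof}

\paragraph{From linear to bilinear.} The hash functions are built from the following objects. The constants in the next three lemmas are absolute.

\begin{lemma}\label{lem:design}
There is a constant $\lambda^*$ with the following property. Let $0<\eta\le1$, let $\lambda\ge\max\{\lambda^*,\eta^{-2}\}$ be an integer, let $H=2^\lambda$, and let $D\le H^{2-\eta}$. There are integers $m=O(\eta^{-4}\lambda)$, $h$, $r$ and $b$, sets $S_1,\dots,S_D\subseteq[m]$ of size $h$, and centers $z_1,\dots,z_H\in\{0,1\}^h$, all computable in $2^{O(m)}$ time, such that
\begin{enumerate}
\item[(a)] $|S_i\cap S_j|\le b$ for $i\ne j$;
\item[(b)] every point of $\{0,1\}^h$ is within distance $r$ of a center;
\item[(c)] $6D\rho(r+b)^2\le1$, where $\rho(k)=2^{-h}\sum_{i\le k}\binom hi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=\eta/144$, $h=\lceil\lambda/\theta^2\rceil$, $b=2\lambda$, $p=\lceil 2eh/b\rceil$ and $m=ph$. Then $m=O(\eta^{-4}\lambda)$ and $h=O(\lambda^2)$.

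(a) A random word in $[p]^h$ agrees with a fixed word in at least $b$ places with probability at most $\binom hbp^{-b}\le 2^{-b}\le1/D$. So we can greedily choose $D$ words, any two of which agree in fewer than $b$ places. A word $w$ gives the set $\{(i,w_i):i\in[h]\}\subseteq[h]\times[p]$, and we identify $[h]\times[p]$ with $[m]$.

(b) Let $r$ be the least integer with $\rho(r)\ge h/H$. For large $\lambda^*$ we have $h/H\le1/2$, so $r\le h/2$. By averaging, some ball of radius $r$ covers a $\rho(r)$ fraction of any given set. After $H$ greedy choices, at most $2^h(1-h/H)^H<1$ points are uncovered. Both greedy procedures take $2^{O(m)}$ time.

(c) Hoeffding's inequality gives $1/H\le\rho(r)\le e^{-2(h/2-r)^2/h}$, so $r\ge h/2-\sqrt{h\lambda}\ge(1/2-\theta)h$. Hence for all $i\ge r-1$,
\[\binom h{i+1}\Big/\binom hi\le\frac{h-r+1}{r}\le1+8\theta.\]
The binomial coefficients increase up to index $r-1$, and $2^{-h}\binom h{r-1}\le\rho(r-1)<h/H$. Therefore
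\[\rho(r+b)\le(h+1)\cdot\frac hH\cdot(1+8\theta)^{b+1}\le(h+1)^2H^{-1+36\theta}=(h+1)^2H^{-1+\eta/4}.\]
It follows that $6D\rho(r+b)^2\le6(h+1)^4H^{-\eta/2}=O(\lambda^8\,2^{-\sqrt\lambda/2})$. This is at most $1$ for large $\lambda^*$.
\end{proof}

The next lemma is the main step. It replaces a matrix with $GD/2$ entries by bilinear forms with $3GH^2$ coefficients in total. For $D\approx H^{2-\eta}$, this is larger by a factor of only about $H^\eta$.

\begin{lemma}\label{lem:bilinear}
Let $H,D,m$ be as in Lemma~\ref{lem:design}, and put $G=2^{3m}$. There is a circuit with $O(mGH^2)$ gates that maps $M\in\F_2^{(G/2)\times D}$ to matrices $T_1,\dots,T_{3G}\in\F_2^{H\times H}$. There is also a circuit with $O(mG)$ gates such that the following holds. For every $v\in\F_2^D$ there are vectors $y_i,y_i'\in\F_2^H$, independent of $M$, for which this circuit maps $(y_i^{\top}T_iy'_i)_{i\le3G}$ to $Mv$. The circuits and the vectors are computable in $G^{O(1)}$ time.
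\end{lemma}

\begin{proof}
\emph{One hash.} Let $X=\{0,1\}^m$. For $\tau\in\{0,1\}^h$, let $\cell(\tau)$ be the least $\sigma\in[H]$ such that $z_\sigma$ is within distance $r$ of $\tau$. Each $x\in X$ hashes $v$ to the vector $y(x)\in\F_2^H$ with coordinates
\[y_\sigma(x)=\sum_{i=1}^Dv_i\cdot\mathbf 1\big[\cell(x|_{S_i})=\sigma\big].\]

Define a linear operator $K_{j,\sigma}$ on functions $f:X\to\F_2$ as follows. For each setting of the variables outside $S_j$, let $K_{j,\sigma}f$ be the unique polynomial of degree at most $r$ in the variables of $S_j$ that agrees with $f$ on the ball of radius $r$ around $z_\sigma$. Put
\[(A_jf)(x)=\sum_{\sigma}y_\sigma(x)\,(K_{j,\sigma}f)(x).\]
Substitute the definition of $y_\sigma$. The term $i=j$ contributes exactly $v_jf(x)$, because $x|_{S_j}$ lies in the ball of its own cell. For $i\ne j$, the indicator $\mathbf 1[\cell(x|_{S_i})=\sigma]$ depends on at most $b$ variables of $S_j$. Hence
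\begin{equation}\label{eq:one}
A_j=v_jI+E_j,\qquad\text{where every $E_jf$ has degree at most $r+b$ in the variables of $S_j$.}
\end{equation}

\emph{Three hashes.} Now consider functions of $x=(x_1,x_2,x_3)\in X^3$. A superscript $k$ on an operator means that it acts on the argument $x_k$. Operators with different superscripts commute. Since $2=0$ and $v_j^2=v_j$ in $\F_2$, equation~\eqref{eq:one} gives
\begin{equation}\label{eq:three}
\sum_{1\le k<l\le3}A_j^kA_j^l=v_jI+\sum_{1\le k<l\le3}E_j^kE_j^l.
\end{equation}
Let $\cF\subseteq X^3$ consist of the triples for which there are $j$ and $k<l$ with $|x_k\cap S_j|\le r+b$ and $|x_l\cap S_j|\le r+b$. This family is closed under taking subsets and does not depend on $v$. By~\eqref{eq:one}, every polynomial in the range of any $E_j^kE_j^l$ is supported on $\cF$. By Lemma~\ref{lem:design}(c),
\[|\cF|\le3D\rho(r+b)^2G\le G/2.\]

\emph{The bilinear forms.} Identify the rows of $M$ with $G/2$ points of $X^3\setminus\cF$. Extend column $j$ by zeros to a function $f_j$ on $X^3$. For $x\in X^3$ and $k<l$, define
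\[T_x^{k,l}[\sigma,\sigma']=\sum_{j}\big(K^k_{j,\sigma}K^l_{j,\sigma'}f_j\big)(x).\]
These are the $3G$ matrices, and the vectors for $T_x^{k,l}$ are $y(x_k)$ and $y(x_l)$. By~\eqref{eq:three},
\[w(x):=\sum_{k<l}y(x_k)^{\top}T_x^{k,l}\,y(x_l)=\sum_j\sum_{k<l}(A_j^kA_j^lf_j)(x)=\sum_jv_jf_j(x)+e(x),\]
where the polynomial $e$ is supported on $\cF$. All the $f_j$ vanish at the points of $\cF$, so $e$ agrees with $w$ there. By Fact~\ref{fact:mobius}, $O(mG)$ gates recover $e$, evaluate it everywhere, and subtract it from $w$. This leaves $Mv$.

\emph{Computing the matrices.} Fix $k,l,\sigma,\sigma'$. For each $j$, let $\cF_j$ be the family of triples with $|x_k\cap S_j|\le r$ and $|x_l\cap S_j|\le r$. It has $\rho(r)^2G\le G/D$ members. The function $K^k_{j,\sigma}K^l_{j,\sigma'}f_j$ is the polynomial supported on $\cF_j$ that agrees with $f_j$ on a translate of $\cF_j$. The translation adds $z_\sigma$ and $z_{\sigma'}$ to the $S_j$-coordinates of $x_k$ and $x_l$. By Fact~\ref{fact:mobius}, its coefficients cost $O(mG/D)$ gates. We add these $D$ coefficient lists, and only then evaluate the sum at all points. This costs $O(mG)$ gates for each of the $3H^2$ choices of $k,l,\sigma,\sigma'$.

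Every step is explicit, and $D,H\le G$. So the circuits and vectors are computable in $G^{O(1)}$ time.
\end{proof}

\paragraph{Recursion.} We apply a smaller scheme to both arguments of the bilinear forms.

\begin{lemma}\label{lem:compose}
Let $H,D,m,G$ be as in Lemma~\ref{lem:bilinear}. An $(N,H)$-scheme with parameters $(s,t,\kappa)$ yields an $(N',D)$-scheme with $N'=N^2G/2$ and parameters $(6s^2,\,6t^2,\,2\kappa+O(m))$.
\end{lemma}

\begin{proof}
Split the $N'$ rows into groups of $G/2$, indexed by $(\alpha,\alpha')\in[N]^2$. Apply Lemma~\ref{lem:bilinear} to each group, obtaining matrices $T_i^{\alpha,\alpha'}$. For each $i\le3G$, form the $NH\times NH$ matrix
\[W_i[(\alpha,\sigma),(\alpha',\sigma')]=T_i^{\alpha,\alpha'}[\sigma,\sigma'].\]
Let $\mathcal E$ be the $sN\times NH$ matrix of the given encoder. The new table consists of the matrices $\mathcal EW_i\mathcal E^{\top}$. It has $3G(sN)^2=6s^2N'$ bits, and $6s^2\ge H^2\ge D$.

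For $y\in\F_2^H$, let $R_y:\F_2^{NH}\to\F_2^N$ be the map that multiplies an $N\times H$ matrix by $y$. The given scheme provides a factorization $R_y=\mathcal D_yP_y\mathcal E$, where $P_y$ selects $tN$ positions and $\mathcal D_y$ is the decoder. For a query $v$, the vectors $y=y_i$ and $y'=y_i'$ of Lemma~\ref{lem:bilinear} are the same in all groups. The values $y^{\top}T_i^{\alpha,\alpha'}y'$ are therefore the entries of
\[R_yW_iR_{y'}^{\top}=\mathcal D_y\,\big(P_y\,\mathcal EW_i\mathcal E^{\top}P_{y'}^{\top}\big)\,\mathcal D_{y'}^{\top}.\]
The middle factor is a $tN\times tN$ submatrix of the table. So we read $3G(tN)^2=6t^2N'$ bits in all, and Lemma~\ref{lem:bilinear} then gives the product in each group.

To encode $W_i$, we run the old encoder on $NH\le sN$ columns and then on $sN$ rows, using at most $2\kappa(sN)^2$ gates. Decoding likewise uses at most $2\kappa(tN)^2$ gates for each $i$. The circuits of Lemma~\ref{lem:bilinear} add $O(N^2mGH^2)=O(ms^2N')$ gates to the encoder and $O(N^2mG)=O(mN')$ gates to the decoder.
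\end{proof}

\paragraph{Parameters.} Put $\delta=\min\{\eps,1/2\}/64$. Fix a constant $h\ge\lambda^*$, divisible by $4$, such that
\[6/\sqrt h\le\delta\qquad\text{and}\qquad6(h+3)\le2^{\delta h}.\]
Given $S$, let $L\ge1$ be the least integer with $\Lambda:=2^Lh\ge8\log S$. Then $\Lambda\le16\log S+2h$ and $L=O(\log\log n)$. Set $\lambda_0=h$, and for $0\le\ell<L$ set
\[\eta_\ell=\max\{\delta/L,\ \lambda_\ell^{-1/2}\},\qquad\lambda_{\ell+1}=\lfloor(2-\eta_\ell)\lambda_\ell\rfloor.\]
Start with the scheme of Lemma~\ref{lem:base}. At step $\ell$, apply Lemma~\ref{lem:compose} with $\eta=\eta_\ell$, $H=2^{\lambda_\ell}$ and $D=2^{\lambda_{\ell+1}}$. Let the resulting $(N,D)$-scheme, with $D=2^{\lambda_L}$, have parameters $(s,t,\kappa)$.

Since $\eta_\ell\lambda_\ell\ge1$, we have $\lambda_{\ell+1}\ge2(1-\eta_\ell)\lambda_\ell\ge1.5\lambda_\ell$. Hence $\sum_\ell\eta_\ell\le\delta+6/\sqrt h\le2\delta$, and
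\[\log D\ge\Lambda\prod_\ell(1-\eta_\ell)\ge(1-2\delta)\Lambda.\]
Each step squares the quantities $6s$ and $6t$. Therefore $s\le2^{(1+\delta)\Lambda}$ and $t\le2^{(0.82+\delta)\Lambda}$, which gives
\[s/D\le2^{3\delta\Lambda}\qquad\text{and}\qquad t/D\le2^{-\Lambda/7}.\]
Step $\ell$ doubles each of $\log N$ and $\kappa$, and adds $O(\eta_\ell^{-4}\lambda_\ell)=O(L^42^\ell)$ to it. Both start as constants, so both end as $O(L^5\Lambda)$. Consequently
\begin{equation}\label{eq:final}
\frac{\kappa s}D=O(2^{4\delta\Lambda})=O(S^\eps),\qquad\frac{\kappa t}D=O(2^{-\Lambda/8})=O(1/S),\qquad\log N=O\big((\log\log n)^5\log S\big).
\end{equation}

We also need to construct the scheme. At every level, $D\le s$, $t\le s\le N$ and $\kappa=O(\log N)$, so the circuits have $O(N^3)$ gates. In Lemma~\ref{lem:compose}, producing the encoder, or the positions and decoder for a given $v$, takes at most $6G$ calls to the smaller scheme and $O((N')^a)$ further time, for an absolute constant $a\ge4$. Since $6GN^a\le(N')^a/2$, induction shows that the construction takes $O(N^a)$ time. By~\eqref{eq:final}, a small enough $c$ ensures $N^a\le\sqrt n$ and $S\le\sqrt n$.

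\paragraph{Preprocessing.} Pad $M$ with zeros and cut it into $O(n^2/(ND))$ blocks of size $N\times D$. Run the encoder on each block. By~\eqref{eq:final}, this takes $O(n^2\kappa s/D)=O(n^2S^\eps)$ time and space.

\paragraph{Query answering.} Cut $v$ into $O(n/D)$ pieces of length $D$. For each piece, construct its positions and decoder once, and apply them to the $O(n/N)$ blocks in those columns. Adding the results gives $Mv$. The time is $O(n^{3/2}+n^2\kappa t/D)=O(n^2/S)$. This proves Theorem~\ref{thm:ds}. \hfill$\Box$

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $n^\gamma\ge2$. Over $\F_2$, just before query number $2^i$ we build the structure of Theorem~\ref{thm:ds} with $S=2^{i+1}$, provided that $S\le n^\gamma$. Building it and answering the next $2^i$ queries costs $O(n^22^{i\eps})$. These costs sum to $O(n^2q^\eps)$. The last structure has $S>n^\gamma/2$, and it answers each later query in $O(n^{2-\gamma})$ time.

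For a Boolean query $v$, form $R=O(\log n)$ vectors, each keeping every $1$ of $v$ independently with probability $1/2$. Return the coordinatewise OR of their products with $M$ over $\F_2$. A zero of the Boolean product is always reported correctly, and a one is missed with probability $2^{-R}$. The time bound follows by replacing $q$ with $qR$, and halving $c$ to absorb the factor $R$ in the second term.
\end{proof}

\subsection{Applications}

\paragraph{Graph queries.} Larsen and Williams~\cite{LW17} observe that one Boolean product with the adjacency matrix decides whether a vertex set is independent, dominating, or a vertex cover. Theorem~\ref{thm:main} therefore gives the following, with $\gamma$ as in that theorem.

\begin{corollary}
On an $n$-vertex graph, any $q\le n^\gamma$ adaptively chosen queries of these kinds can be answered whp in $O(n^2(q\log n)^\eps)$ total time, preprocessing included.
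\end{corollary}

\paragraph{Iterated products.} A short warm-up also helps offline, when each vector depends on the previous product and the products cannot be batched.

\begin{corollary}
Given $M\in\F_2^{n\times n}$, $v\in\F_2^n$ and $q\le n^\gamma$, the vectors $Mv,M^2v,\dots,M^qv$ can be computed deterministically in $O(n^2q^\eps)$ time.
\end{corollary}

\subsection{Polylogarithmic Overhead over the Boolean Semiring}

We now prove Theorem~\ref{thm:polylog}. As in~\cite{LW17}, we remember all-zero submatrices, and find the entries they do not cover by listing orthogonal vectors with the polynomial method of Abboud, Williams and Yu~\cite{AWY15}. We make two changes. The listing costs only polylogarithmic time per reported pair, and the reported pairs are charged to entries that are never examined again.

It suffices to treat $q=\lfloor2^{c\sqrt{\log n}}\rfloor$ for a small constant $c$. Put $w=\lceil n/q\rceil$. We use Coppersmith's theorem that a $k\times k^{0.1}$ matrix and a $k^{0.1}\times k$ matrix over $\F_2$ can be multiplied in $k^2(\log k)^{O(1)}$ time~\cite{Cop82}; see~\cite{Wil14} for an exposition. Two Boolean vectors are \emph{orthogonal} if their supports are disjoint.

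\begin{lemma}\label{lem:list}
Suppose we are given at most $n$ vectors $a_i\in\{0,1\}^q$, at most $w$ vectors $b_j\in\{0,1\}^q$, and a constant-time test for whether $a_i$ and $b_j$ are orthogonal. Then all $K$ orthogonal pairs can be listed whp in $\tilde O(K+n^2/q^2)$ time.
\end{lemma}

\begin{proof}
Let $K_i$ be the number of $b_j$ orthogonal to $a_i$. By a Chernoff bound, testing $O(q\log n)$ random indices $j$ gives whp a power of two $k_i$ with $K_i+w/q\le k_i=O(K_i+w/q)$. For each of the $O(\log n)$ values $k$, let $R_k=\{i:k_i=k\}$, and repeat the following experiment $O(\log n)$ times.

Let $d=\lceil\log q\rceil$. Choose uniform bits $\pi_{l,u}$ and form the Razborov--Smolensky polynomial
\[P(a,b)=\prod_{l=1}^d\Big(1+\sum_{u=1}^q\pi_{l,u}\,a[u]\,b[u]\Big)\]
over $\F_2$. It is $1$ on orthogonal pairs, and is $1$ with probability at most $1/q$ on any other pair. Throw the indices $j$ independently into $4k$ bins. For each $i\in R_k$ and each bin, compute the bitwise XOR of the indices $j$ in the bin with $P(a_i,b_j)=1$. Report the result if it is a valid index that passes the test with $a_i$.

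For an orthogonal pair $(i,j)$, the expected number of other indices contributing to the bin of $j$ is at most $(K_i+w/q)/(4k)\le1/4$. So the pair is reported with probability at least $3/4$ in each experiment, and all pairs are found whp. Duplicates are removed by sorting.

Multiplying out $P$ writes it as an inner product of a vector depending on $a$ and a vector depending on $b$. Their length is $(q+1)^d\le n^{0.05}$ for small $c$. Thus each bit position of the XORs is given by a product of an $|R_k|\times n^{0.05}$ matrix and an $n^{0.05}\times4k$ matrix, which we form in $\tilde O(n^{1.05})$ time. Applying Coppersmith's theorem to $\sqrt n\times\sqrt n$ tiles of the output takes $\tilde O(|R_k|k+n^{3/2})$ time. Finally, $\sum_k|R_k|k=O(K+nw/q)$.
\end{proof}

\paragraph{Preprocessing.} Split the columns into at most $q$ blocks of at most $w$ columns. For each block and each query processed so far, we will record one all-zero submatrix of that block. An entry of $M$ is \emph{unseen} if it lies in no recorded submatrix. We keep a table marking the unseen entries, initialized in $O(n^2)$ time.

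\paragraph{Query answering.} Let $U$ be the set of all rows, and go through the blocks in order. For the current block, let $V$ be the set of its columns on which the query is $1$.
\begin{enumerate}
\item List the unseen entries of $U\times V$. To do so, describe each row and column by the vector in $\{0,1\}^q$ indicating which of the block's recorded submatrices use it. An entry is unseen exactly when its two vectors are orthogonal. So Lemma~\ref{lem:list} applies, with the table as the test.
\item Inspect the listed entries of $M$, and remove from $U$ every row in which a $1$ is found.
\item Record the remaining submatrix $U\times V$, and mark its listed entries as seen.
\end{enumerate}
Seen entries are zero, so the recorded submatrix is all-zero. After the last block, $U$ is exactly the set of rows on which the product is $0$.

A listed entry either becomes seen, which happens at most $n^2$ times overall, or lies in a row that is leaving $U$. A row leaves $U$ at most once per query, with at most $w$ listed entries. So at most $n^2+qnw=O(n^2)$ entries are listed over all queries. There are at most $q^2$ calls to Lemma~\ref{lem:list}, and the total time is $\tilde O(n^2)$. This proves Theorem~\ref{thm:polylog}. \hfill$\Box$

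\section{Conclusion}

We have shown that $q$ online products cost only about $q^\eps$ times as much as one, for $q$ up to $2^{(\log n)^{1-o(1)}}$. The statement one would like is the full online analogue of Coppersmith's theorem: $n^{\Omega(1)}$ online products in $n^{2+o(1)}$ total time. This would refute the OMV conjecture in a strong form, and we have not proved it.

The obstacle is the number of rows. A saving of $S$ takes about $\log\log S$ applications of Lemma~\ref{lem:compose}, and each contributes a factor $S^{\Omega(1)}$ to the final number of rows. Better parameters in Lemma~\ref{lem:design} could lower the exponent $5$, but cannot take this recursion past a saving of $n^{O(1/\log\log n)}$.

Our proof also depends on characteristic two, through identity~\eqref{eq:three}. A version over the integers with equally small storage would make the Boolean algorithm deterministic. Finally, can the factor $q^\eps$ be replaced by a polylogarithmic one throughout the range of Theorem~\ref{thm:main}?

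\end{document}
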